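\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The obstacle problem for fractional sub-Laplacians]{The obstacle problem for fractional sub-Laplacians in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
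We prove the optimal regularity of solutions to the obstacle problem for fractional powers of a sub-Laplacian in a Carnot group of arbitrary step. We also show that the free boundary is a Euclidean $C^{1,\alpha}$ hypersurface, possibly with characteristic points, outside a closed set whose codimension is at least two for almost every height of the obstacle. The proof uses no monotonicity formula. It rests on a Harnack inequality for quotients of solutions, uniform with respect to a nonnegative potential.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

In Euclidean space, the obstacle problem for the fractional Laplacian,
\[
\min\{(-\Delta)^s u,\,u-\psi\}=0\quad\text{in }\R^n,\qquad 0<s<1,
\]
governs the optimal stopping of stable processes, the equilibrium of repelling particles and, for $s=1/2$, the thin obstacle problem. Its theory is well developed:
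\begin{itemize}
\item after the works \cite{AC,ACS,Si}, Caffarelli, Salsa \& Silvestre \cite{CSS} proved that $u\in C^{1,s}$. They also proved that the free boundary is $C^{1,\alpha}$ near the \emph{regular} points, where $u-\psi$ grows like $r^{1+s}$. More general operators are treated in \cite{CRS,FRS2};
\item at the other free boundary points $u-\psi$ has a second order expansion \cite{GP,GRO,BFR};
\item for almost every height of the obstacle, these other points form a set of lower dimension than the free boundary \cite{FR,FT,CC}.
\end{itemize}
The results for $(-\Delta)^s$ were obtained by combining the extension of Caffarelli \& Silvestre \cite{CS} with monotonicity formulas, above all Almgren's.

For a sub-Laplacian $\cL$ in a Carnot group $\G$ the picture is quite different:
\begin{itemize}
\item Ferrari \& Franchi \cite{FF}, who list the thin obstacle problem first among their motivations, constructed the extension for $\cL^s$ and proved the Harnack inequality. But Almgren's frequency is known to be monotone only under additional assumptions \cite{GR}, and the natural Alt--Caffarelli--Friedman formula fails \cite{FeFo};
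\item for fractional obstacle problems, existence and continuity of solutions are known in Heisenberg groups \cite{Pi}. We know of no result on optimal regularity or on the free boundary;
\item for $s=1$, optimal regularity is proved in \cite{DGS}. The regularity theorem for the free boundary of Danielli, Garofalo \& Petrosyan \cite{DGP} concerns groups of step two and non-characteristic points.
\end{itemize}
The question is then whether the Euclidean theory has a counterpart for $\cL^s$. We show that it does, in every Carnot group.

Let $\G\simeq\R^n$ have homogeneous dimension $Q\ge2$. Fix $0<s<1$ and $\varphi\in C_c^\infty(\G)$. For $c>0$ let $u=u_c$ be the continuous function, vanishing at infinity, such that
\begin{equation}\label{OP}
u\ge\varphi-c,\qquad \cL^su\ge0\ \text{ in }\G,\qquad \cL^su=0\ \text{ in }\{u>\varphi-c\}.
\end{equation}
Every smooth obstacle $\psi$ with $\{\psi>0\}$ bounded can be brought to this form (Remark \ref{general}). We put
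\[
v=v_c=u_c-\varphi+c,\qquad \Lambda=\Lambda_c=\{v_c=0\},
\]
so that $\partial\Lambda$ is the free boundary. We write $d$ for the Carnot--Carath\'eodory distance, $B_r(x)$ for its balls, $|y|=d(0,y)$, and $y'$ for the horizontal component of $y$. The Hausdorff measures of $d$ and of the Euclidean distance are $\cH^k_d$ and $\cH^k$.

\medskip
\noindent\textbf{Theorem.} \textsl{There is $\alpha>0$, depending only on $\G$ and $s$, such that the following statements hold.
\begin{itemize}
\item[i)] With respect to $d$, the horizontal gradient $\nabla_\G u$ is H\"older continuous of exponent $s$, and $\cL^su$ is H\"older continuous of exponent $1-s$.
\item[ii)] Each $x_0\in\partial\Lambda$ is either \emph{regular}, that is, for some $C=C(x_0)$,
\[
C^{-1}r^{1+s}\le\sup_{B_r(x_0)}v\le Cr^{1+s}\qquad\text{for small }r,
\]
or \emph{degenerate}, that is, for some quadratic form $p\ge0$,
\[
v(x_0y)=p(y')+o(|y|^2)\qquad\text{as }y\to0.
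\]
\item[iii)] There is a closed set $\Sigma\subset\partial\Lambda$ such that $\partial\Lambda\setminus\Sigma$ is a hypersurface of class $C^{1,\alpha}$ in the Euclidean sense. The regular points are exactly the non-characteristic points of this hypersurface.
\item[iv)] For almost every $c>0$, denoting by $S$ the set of degenerate points,
\[
\cH_d^{Q-1}(\partial\Lambda)+\cH_d^{Q-2}(S)+\cH^{n-1}(\partial\Lambda)+\cH^{n-2}(\Sigma)<\infty .
\]
\end{itemize}}
\medskip

The exponents in i) are optimal. Characteristic points do occur, and they cannot be removed by changing $c$ (Remark \ref{sharp}). When $\G=\R^n$, statements i)--iii) are known and better bounds than iv) are available, so there only the proof is new. We do not study higher regularity of the free boundary.

The proof treats the height $c$ as a further variable. The function $h=\partial_cv$ is a nonnegative solution of the linearized problem. The right-invariant derivatives of $v$, horizontal or not, solve the same problem with a smooth source. A Harnack inequality for quotients then gives a factorization
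\[
X_kv=h\,N_k,\qquad k=1,\dots,n,
\]
where the vector $N$ is H\"older continuous across the whole free boundary. Second derivatives of $v$ are supersolutions, and hence are bounded below by $-Ch$. Now let $\tau(x)$ be the height at which $x$ leaves the contact set. The last bound can be integrated, and it yields
\[
\tau(x_0y)\le c-\scal{N(x_0)}{y}+C\|y\|^2\qquad\text{for }x_0\in\partial\Lambda_c ,
\]
where $\|\cdot\|$ is the Euclidean norm. This inequality does the work of the monotonicity formulas. If $N(x_0)'\ne0$, it provides a paraboloid outside the contact set, on which barriers can be built. If $N(x_0)'=0$, it says that changing $c$ by $Cr^2$ removes all contact from $B_r(x_0)$. The expansion in ii) then follows from the interior Harnack inequality, and iv) follows by counting.

Several ingredients come from earlier work. Right-invariant derivatives were used for obstacle problems in \cite{DGP}. The Euclidean analogue of the equation $\cL^{1-s}(\cL^su)=\cL u$ is exploited in \cite{CF,BFR}. Monotone families of solutions and the counting argument are those of \cite{Mo,FRS1,FR}. Our estimate for quotients is a variant of the nonlocal boundary Harnack principle in arbitrary open sets \cite{BKuK,BKK,RS2}, and our barrier is modelled on \cite{RS1}. As far as we know, the inequality for $\tau$ and its use in place of a monotonicity formula are new.

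Section \ref{prelim} contains notation and standard facts. Section \ref{linear} is devoted to the linear estimates. In Section \ref{main} we construct the solution and prove the Theorem.

\section{Preliminary results}\label{prelim}

We refer to \cite{BLU,FS} for Carnot groups. Let $\G$ have step $\kappa$ and Lie algebra $V_1\oplus\dots\oplus V_\kappa$, with $m=\dim V_1\ge2$. We identify the group and the algebra with $\R^n$ by exponential coordinates in an adapted basis $e_1,\dots,e_n$. Thus $x^{-1}=-x$, and $t\mapsto tz$ is a one-parameter subgroup. If $e_k\in V_i$ we put $d_k=i$. The dilations are $\delta_rx=(r^{d_k}x_k)_k$, and $Q=\sum d_k$. The Haar measure is the Lebesgue measure. We denote by $\scal{\cdot}{\cdot}$ and $\|\cdot\|$ the Euclidean scalar product and norm, and we put $x'=(x_1,\dots,x_m)$.

Let $X_k$ be the left-invariant vector field with $X_k(0)=e_k$, and let
\[
\nabla_\G=(X_1,\dots,X_m),\qquad \cL=-\sum_{j=1}^mX_j^2 .
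\]
We write $B_r=B_r(0)$. We have $\|x'\|\le|x|$ and $|x_k|\le C|x|^{d_k}$. On bounded sets,
\[
C^{-1}\|x-y\|\le d(x,y)\le C\|x-y\|^{1/\kappa}.
\]
Integration along a geodesic gives
\begin{equation}\label{taylor}
|w(xy)-w(x)-\scal{\nabla_\G w(x)}{y'}|\le C|y|^2\max_{i,j\le m}\sup_{B_{|y|}(x)}|X_iX_jw| .
\end{equation}

For $z\in\R^n$, the right-invariant derivative in the direction $z$ is
\[
D_zw(x)=\frac{d}{dt}\Big|_{t=0}w\big((tz)x\big).
\]
It is linear in $z$. The map $\Ad_xy=xyx^{-1}$ is linear in $y$, and
\begin{equation}\label{ad}
x(ty)=(tz)x,\qquad \sum_ky_kX_kw(x)=D_zw(x),\qquad\text{if }z=\Ad_xy .
\end{equation}

We recall the facts on fractional powers that we need; see \cite[Section 3]{Fo} and \cite[Section 3]{FF}. The heat kernel $H_t$ of $\cL$ is a nonnegative Schwartz function with $H_t(y^{-1})=H_t(y)$ and $H_t=t^{-Q/2}H_1\circ\delta_{1/\sqrt t}$. For $0<\sigma<1$ the kernels
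\[
K_\sigma=\frac{\sigma}{\Gamma(1-\sigma)}\int_0^\infty t^{-1-\sigma}H_t\,dt,\qquad
R_\sigma=\frac1{\Gamma(\sigma)}\int_0^\infty t^{\sigma-1}H_t\,dt
\]
are even, and they are positive and smooth away from $0$. They are homogeneous of degrees $-Q-2\sigma$ and $-Q+2\sigma$ respectively. In particular, for $|x|\le|y|/2$,
\begin{equation}\label{kernel}
K_\sigma(x^{-1}y)\approx K_\sigma(y)\approx|y|^{-Q-2\sigma},\qquad
|K_\sigma(x^{-1}y)-K_\sigma(y)|\le C\frac{|x|}{|y|}K_\sigma(y).
\end{equation}
If $w$ is bounded, and smooth near $x$, then
\[
\cL^\sigma w(x)=\frac12\int_\G\big(2w(x)-w(xy)-w(xy^{-1})\big)K_\sigma(y)\,dy .
\]
This operator is symmetric, so $\cL^\sigma w$ is defined as a distribution for every bounded $w$. If $x$ lies in a ball $B$, then
\begin{equation}\label{cut}
\cL^\sigma(w\chi_B)(x)=\cL^\sigma w(x)+\int_{B^c}w(y)K_\sigma(x^{-1}y)\,dy .
\end{equation}

Put $G_\sigma\nu(x)=\int\nu(xy)R_\sigma(y)\,dy$ and $G=G_s$. For $\nu\in C_c^\infty(\G)$,
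\begin{equation}\label{calculus}
\cL^\sigma G_\sigma\nu=G_\sigma\cL^\sigma\nu=\nu,\qquad \cL G\nu=\cL^{1-s}\nu,\qquad \cL^{1-s}\cL^s\nu=\cL\nu .
\end{equation}
The identities $\cL^sG\nu=\nu$ and $\cL G\nu=\cL^{1-s}\nu$ hold in the sense of distributions for bounded $\nu$ with compact support. Let $C_0(\G)$ be the space of continuous functions vanishing at infinity. If $E$ is compact, $G$ is a compact operator from $L^\infty(E)$ to $C_0(\G)$.

All these operators commute with left translations. Hence they commute with $D_z$ and with \emph{left mollification}, that is, with the averaging of $w(z\,\cdot)$ against a smooth probability density concentrated near $z=0$.

\begin{lemma}\label{mp}
If $w\in C_0(\G)$ and $\cL^sw\le0$ in $\{w>0\}$ in the sense of distributions, then $w\le0$.
\end{lemma}

\begin{proof}
Suppose $M=\max w>0$. The left mollifications $\bar w$ of $w$ converge uniformly to $w$. So they eventually attain their positive maximum in the compact set $\{w\ge M/2\}$, where $\cL^s\bar w\le0$. But $\cL^s\bar w>0$ at such a maximum.
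\end{proof}

Applied to the difference of two solutions, Lemma \ref{mp} shows that \eqref{OP} has at most one solution.

\section{Harnack inequalities for fractional sub-Laplacians}\label{linear}

In this section $0<\sigma<1$, $K=K_\sigma$, and
\[
\cA=\cL^\sigma+q,\qquad q\ge0\text{ continuous}.
\]
The constants do not depend on $q$. By translation, all statements hold for balls with arbitrary centre.

\begin{lemma}\label{comp}
Let $A,M\ge0$. Let $w,\xi$ be bounded functions with $w\le M$ and $\xi\ge0$ in $\G$, and let $w$ be continuous in $B_r$. Suppose that in $U=B_r\cap\{w>0\}$ both functions are smooth and
\[
\cA w\le A,\qquad \cA\xi\ge1 .
\]
Then $w\le(A+CMr^{-2\sigma})\,\xi$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B_{3r/4})$ with $0\le\eta\le1$, $\eta=1$ in $B_{r/2}$ and $|\cL^\sigma\eta|\le Cr^{-2\sigma}$. For $\lambda>A+CMr^{-2\sigma}$ put
\[
\bar w=w-M(1-\eta)-\lambda\xi .
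\]
Then $\bar w\le w$ in $\G$, and $\bar w\le0$ outside $B_{3r/4}$. If $\sup\bar w>0$, the supremum is therefore attained at a point of $U$, where $\cA\bar w\ge0$. This is impossible, since $\cA\bar w\le A+CMr^{-2\sigma}-\lambda<0$ in $U$.
\end{proof}

We use the weighted average
\[
[w]_r=r^{2\sigma}\int_\G\frac{|w(y)|}{(r+|y|)^{Q+2\sigma}}\,dy .
\]

\begin{proposition}\label{interior}
Let $w$ be bounded. The following hold, with equations and inequalities understood in the sense of distributions in $B_{2r}$.
\begin{itemize}
\item[a)] If $\cL^\sigma w\le A$ with $A\ge0$, then $w\le C([w]_r+Ar^{2\sigma})$ a.e.\ in $B_r$.
\item[b)] If $\cL^\sigma w=0$, then $w$ is smooth in $B_{2r}$, and each derivative of $w\circ\delta_r$ is bounded in $B_1$ by a constant times $[w]_r$.
\item[c)] If $w\ge0$ in $\G$ and $\cL^\sigma w\le0$, then $[w]_r\le Cr^{2\sigma}\int_{B_r^c}wK$.
\item[d)] If $w\ge0$ is continuous in $\G$ and $\cL^\sigma w\ge0$, then $[w]_r\le Cw(0)$.
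\end{itemize}
\end{proposition}

Together, a) and d) give back the Harnack inequality of \cite{FF} for bounded continuous solutions.

\begin{proof}
We may take $r=1$. Let $\zeta\in C_c^\infty(B_1)$ be nonnegative and equal to $1$ near $0$, and let $\phi=\cL^\sigma((1-\zeta)R_\sigma)$. By \eqref{calculus}, $\cL^\sigma(\zeta R_\sigma)$ is the Dirac mass at $0$ minus $\phi$. Hence, for smooth $w$,
\[
w(x)=\int w(y)\phi(x^{-1}y)\,dy+\int(\cL^\sigma w)(xy)\,\zeta(y)R_\sigma(y)\,dy .
\]
The function $\phi$ is smooth, and $\phi(y)=\int(\zeta R_\sigma)(z)K(y^{-1}z)\,dz$ outside $B_1$. So, for $x\in B_1$, each $x$-derivative of $\phi(x^{-1}y)$ is $O((1+|y|)^{-Q-2\sigma})$. After left mollification, this proves a) and b).

For c), take $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$. Then $\cL^\sigma\eta\ge C^{-1}$ in $B_1$ and $|\cL^\sigma\eta|\le CK$ outside $B_1$. The inequality $\int w\,\cL^\sigma\eta\le0$ gives $\int_{B_1}w\le C\int_{B_1^c}wK$.

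For d), we may assume that $w$ is smooth. Let $\rho\le1$ and $T_\rho=\int_{B_\rho^c}wK$. By \eqref{kernel} and \eqref{cut}, $\cL^\sigma(w\chi_{B_\rho})\ge T_\rho/C$ in $B_{\rho/2}$. Lemma \ref{comp}, applied to the constant function $1$ with $q=0$, gives $\rho^{2\sigma}T_\rho\le Cw(0)$. We multiply by $\rho^Q$ and sum over $\rho=2^{-k}$, $k\ge0$.
\end{proof}

The next result is the main linear estimate. It does not deteriorate when $q$ is very large on an arbitrary set, which is why it survives at a free boundary.

\begin{theorem}[Harnack inequality for quotients]\label{quotient}
There are $\alpha_0\in(0,1]$ and $C$, depending only on $\G$ and $\sigma$, with the following property. Let $h>0$ and $w$ be smooth and bounded, with
\[
\cA h=0,\qquad \cA w=g,\qquad |w|\le h\qquad\text{in }\G .
\]
Assume that $|g(x)-g(0)|\le|x|\int_{B_1^c}hK$ for $x\in B_1$. Then
\[
\osc_{B_r}\frac wh\le Cr^{\alpha_0}\qquad\text{for all }r>0 .
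\]
\end{theorem}

\begin{proof}
We shall choose $\rho\in(0,1)$, and then $\alpha_0\le1$ with $\rho^{\alpha_0}\ge1/2$. We construct nested intervals $I_j=[m_j,M_j]$ of length $2\rho^{j\alpha_0}$ such that $w/h\in I_j$ in $B_{\rho^j}$. The interval $I_0=[-1,1]$ contains all the values of $w/h$.

Suppose that $I_0,\dots,I_j$ are given. Put
\[
r=\rho^j,\qquad \omega=2r^{\alpha_0},\qquad T=\int_{B_r^c}hK,\qquad w_1=w-m_jh,\qquad w_2=M_jh-w .
\]
Then $w_1,w_2\ge0$ in $B_r$ and $w_1+w_2=\omega h$. Since the intervals are nested,
\begin{equation}\label{growth}
|w_i(y)|\le2\Big(\frac{|y|}\rho\Big)^{\alpha_0}h(y)\le2\omega\frac{|y|}r\,h(y)\qquad\text{for }|y|\ge r .
\end{equation}
By \eqref{cut}, in $B_{r/2}$ we have
\[
F_i(x):=\cA(w_i\chi_{B_r})(x)=(-1)^{i-1}g(x)+\int_{B_r^c}w_i(y)K(x^{-1}y)\,dy .
\]
Thus $F_1(0)+F_2(0)=\omega T$. From \eqref{kernel}, \eqref{growth}, the assumption on $g$ and $r\le\omega$, we get
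\[
|F_i(x)-F_i(0)|\le C\frac{|x|}r\,\omega T .
\]
So there is $\theta\in(0,1/2)$, depending only on $\G$ and $\sigma$, such that $F_i\ge\omega T/4$ in $B_{\theta r}$ for one of the indices $i$.

Since $\cL^\sigma h=-qh\le0$, Proposition \ref{interior} a) and c) give $h\le Cr^{2\sigma}T$ in $B_r$. Moreover $\cA(h\chi_{B_r})\le CT$ in $B_{r/2}$. We apply Lemma \ref{comp} in $B_{\theta r}$ to $h\chi_{B_r}$ and $\xi=4w_i\chi_{B_r}/(\omega T)$. It gives
\[
w_i\ge\lambda\,\omega h\qquad\text{in }B_{\theta r/2},
\]
with $\lambda\in(0,1/2)$ depending only on $\G$ and $\sigma$. Choose $\rho=\theta/2$, and $\alpha_0\le1$ with $\rho^{\alpha_0}\ge1-\lambda$. Then $I_{j+1}$ is obtained by moving one endpoint of $I_j$.
\end{proof}

Finally we need a barrier at a non-characteristic point.

\begin{lemma}\label{barrier}
Let $\Phi$ be smooth, with $0\le\Phi(0)\le1$ and $\|\nabla_\G\Phi(0)\|=1$. Suppose that $|X_iX_j\Phi|\le M$ in $B_2$ for $i,j\le m$. There are $\rho\in(0,1/2)$ and $C$, depending only on $\G,\sigma,M$, such that $b=(\Phi_+)^\sigma\chi_{B_\rho}$ satisfies
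\[
1\le\cL^\sigma b\le C\qquad\text{in }B_{\rho/2}\cap\{\Phi>0\}.
\]
\end{lemma}

\begin{proof}
Let $b_1=(\Phi_+)^\sigma\chi_{B_1}$. Take $x\in B_{1/2}$ so close to $0$ that $a=\nabla_\G\Phi(x)$ has $\|a\|\ge1/2$, and suppose $t=\Phi(x)>0$. Put $b_0(y)=(t+\scal a{y'})_+^\sigma$.

By homogeneity and symmetry, the image of $K\,dy$ under $y\mapsto\scal a{y'}$ is a multiple of $|\xi|^{-1-2\sigma}d\xi$ on $\R\setminus\{0\}$. It is classical that $(-\Delta)^\sigma\xi_+^\sigma=0$ on $(0,\infty)$. Hence $\cL^\sigma b_0(0)=0$.

By \eqref{taylor}, $|b_1(xy)-b_0(y)|\le Ct^{\sigma-1}|y|^2$ for $|y|\le t/C$. For $t/C\le r\le1/2$, integrating first in the direction of $a$, we have
\begin{align*}
\int_{B_r}|b_1(xy)-b_0(y)|\,dy
&\le\int_{B_r}\big[(t+\scal a{y'}+Cr^2)_+^\sigma-(t+\scal a{y'}-Cr^2)_+^\sigma\big]\,dy\\
&\le Cr^{Q+1+\sigma}.
\end{align*}
Summing over dyadic annuli gives $\int_{B_{1/2}}|b_1(xy)-b_0(y)|K(y)\,dy\le C$. The integral over $B_{1/2}^c$ is bounded as well, so $|\cL^\sigma b_1(x)|\le C$.

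For small $\rho$, by \eqref{taylor}, $\Phi\ge\rho/C$ on a fixed fraction of $B_{2\rho}\setminus B_\rho$. So, by \eqref{cut},
\[
\rho^{-\sigma}/C\le\cL^\sigma b-\cL^\sigma b_1\le C\rho^{-2\sigma}\qquad\text{in }B_{\rho/2}\cap\{\Phi>0\}.
\]
It remains to fix $\rho$ small.
\end{proof}

\section{Main results}\label{main}

We begin with a penalized problem. Let $\beta\in C^\infty(\R)$ be convex, with $\beta=0$ on $(-\infty,0]$ and $\beta>0$ on $(0,\infty)$. Put $\beta_\eps(t)=\beta(t/\eps)$. We take $\alpha_0$ from Theorem \ref{quotient} with $\sigma=s$.

\begin{proposition}\label{penal}
For $\eps,c>0$ there is a unique $u\in C_0(\G)$ such that
\[
u=G\mu,\qquad\text{where }\mu=\beta_\eps(-v),\quad v=u-\varphi+c .
\]
It is a smooth function of $(x,c)$. Put $h=\partial_cv$. There are $C_0$ and $L\ge1$, independent of $\eps$ and $c$, such that:
\begin{itemize}
\item[a)] $0\le\mu\le C_0$ and $\supp\mu\subset\supp\varphi\subset B_L$;
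\item[b)] $0<h\le1$ in $\G$, and $h\ge1/2$ outside $B_L$;
\item[c)] for all $z\in\R^n$ and $a\in\R$,
\[
|D_zv|\le C_0\|z\|h,\qquad (D_z+a\partial_c)^2v\ge-C_0\|z\|^2h ;
\]
\item[d)] the vector $\tilde N$ defined by $D_zv=h\scal{\tilde N}z$ satisfies
\[
\|\tilde N(x)-\tilde N(y)\|\le C_0\,d(x,y)^{\alpha_0}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: existence and smoothness.} The map $u\mapsto G\beta_\eps(\varphi-c-u)$ is continuous from the nonnegative cone of $C_0(\G)$ into a compact subset of that cone. So it has a fixed point by Schauder's theorem. Uniqueness follows from Lemma \ref{mp}.

Let $q=\beta_\eps'(-v)\ge0$. Both $\mu$ and $q$ are supported in $\supp\varphi$, because $u\ge0$. The map
\[
(u,c,z)\mapsto u-G\beta_\eps\big(\varphi(z\,\cdot)-c-u\big)\in C_0(\G)
\]
is smooth near our solution, at $z=0$. Its derivative in $u$ is $w\mapsto w+G(qw)$. This is a compact perturbation of the identity, and it is injective by Lemma \ref{mp}. By the implicit function theorem and uniqueness, $(c,z)\mapsto u_c(z\,\cdot)$ is a smooth map into $C_0(\G)$.

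\textbf{Step 2: proof of a) and b).} Let $f=-\cL^s\varphi$, so that $\cL^sv=f+\mu$. Note that $v\to c$ at infinity. If $\mu\not\equiv0$, then $\mu$ is maximal at a minimum point of $v$, where $\mu\le-f$. This proves a).

Let $\cA=\cL^s+q$ and $\partial=D_z+a\partial_c$. Differentiating the equation, and using $\beta''\ge0$, we find
\begin{equation}\label{linearized}
\cA h=0,\qquad \cA D_zv=D_zf,\qquad \cA\,\partial^2v\ge D_z^2f .
\end{equation}
Since $h\to1$ at infinity, a nonpositive minimum of $h$ would give $\cA h<0$. So $h>0$. Also $h=1-G(qh)$, so $0\le G(qh)<1$. Evaluating this at a point of $\supp\varphi$ gives $\int qh\le C$. Hence $1-h\le C|x|^{2s-Q}$ for large $|x|$, and b) follows.

\textbf{Step 3: proof of c).} We have
\[
\cL^s\partial^2u+q\,(\partial^2u-D_z^2\varphi)\ge0 .
\]
At a negative minimum of $\partial^2u$ the first term is negative, so $\partial^2u>D_z^2\varphi$ there. Thus $\partial^2v\ge-C\|z\|^2$ in $\G$. The same argument gives $|D_zv|\le C\|z\|$. By b), this proves c) outside $B_L$.

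By b) and \eqref{cut},
\begin{equation}\label{hsuper}
\cA(h\chi_{B_{4L}})\ge C^{-1}\qquad\text{in }B_{2L}.
\end{equation}
We apply Lemma \ref{comp} in $B_{2L}$, with $\xi=Ch\chi_{B_{4L}}$, to the functions $\pm D_zv$ and $-\partial^2v$. By \eqref{linearized}, this gives c) in $B_L$.

\textbf{Step 4: proof of d).} The function $D_zf=-\cL^sD_z\varphi$ is Lipschitz with respect to $d$, with constant $C\|z\|$. By b), $\int_{B_1^c}h(xy)K_s(y)\,dy\ge C^{-1}$ for every $x$. So Theorem \ref{quotient} applies, at every centre, to $w=D_zv/(C\|z\|)$ with $C$ large.
\end{proof}

We now write $u^\eps_c,v^\eps_c,\dots$ for the penalized quantities, and let $\eps\to0$. By a) and the compactness of $G$, a subsequence of $u_c^\eps$ converges uniformly to $u_c=G\mu_c$, where $\mu_c$ is the weak-$*$ limit of $\mu_c^\eps$. Again by a), $v_c^\eps\ge-C\eps$, so $v_c\ge0$. Clearly $\mu_c=0$ in $\{v_c>0\}$. Hence $u_c$ is the solution of \eqref{OP}, $\cL^su_c=\mu_c$, and by uniqueness the whole family converges. The contact set $\Lambda_c$ is a compact subset of $\supp\varphi$.

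The following properties pass to the limit. For $0<c<\bar c$,
\begin{equation}\label{mono}
0\le v_{\bar c}-v_c\le\bar c-c,\qquad 0\le\mu_{\bar c}\le\mu_c\le C_0,\qquad c\mapsto v_c(x)\text{ is convex}.
\end{equation}
By c) and \eqref{ad}, for $x$ in a bounded set,
\begin{equation}\label{semiconvex}
t\mapsto v_c\big(x(ty)\big)+C\|y\|^2t^2\quad\text{is convex for every }y\in\R^n .
\end{equation}
In particular $\cL u_c\le C$ on bounded sets. We define
\[
\tau(x)=\sup\big(\{0\}\cup\{c>0:v_c(x)=0\}\big).
\]
Then $0\le\tau\le\|\varphi\|_\infty$ and $\Lambda_c=\{\tau\ge c\}$.

From now on we fix $c_*>0$ and consider $c\ge c_*$. Constants may depend on $c_*$, but not on $c$. We often omit the index $c$, and we write $\Omega=\{v>0\}$.

\begin{theorem}\label{key}
For each $c$ there are functions $h:\G\to[0,1]$ and $N:\G\to\R^n$ with the following properties.
\begin{itemize}
\item[a)] On bounded sets, $N$ is bounded and $\alpha_0$-H\"older continuous with respect to $d$, uniformly in $c$.
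\item[b)] $\cL^sh=0$ in $\Omega$, and $h\ge1/2$ outside $B_L$.
\item[c)] $v$ is locally Lipschitz in the Euclidean sense, and $X_kv=hN_k$ for $k=1,\dots,n$. This holds a.e.\ in $\G$ and everywhere in $\Omega$.
\item[d)] For all $x_0\in\partial\Lambda_c$ and $y\in\G$,
\begin{equation}\label{star}
\tau(x_0y)\le c-\Psi(y),\qquad\text{where }\Psi(y)=\scal{N(x_0)}y-C\|y\|^2 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Along a subsequence, $\tilde N_c^\eps\to\tilde N$ locally uniformly and $h_c^\eps\to h$ weakly-$*$. Define $N$ by $\scal{N(x)}y=\scal{\tilde N(x)}{\Ad_xy}$. On each compact subset of $\Omega$, the potential $q$ vanishes for small $\eps$. So a)--c) follow from Proposition \ref{penal}, \eqref{ad} and Proposition \ref{interior} b).

To prove d), fix $x\in\G$ and $z$ with $C_0\|z\|<c_*$. For $0\le t\le1$ put
\[
c(t)=c-t\scal{\tilde N_c^\eps(x)}z+\tfrac12C_0\|z\|^2t^2>0,\qquad \gamma(t)=v^\eps_{c(t)}\big((tz)x\big).
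\]
By the definition of $\tilde N_c^\eps$, we have $\gamma'(0)=0$. By Proposition \ref{penal} c), with $a=c'(t)$,
\[
\gamma''=(D_z+a\partial_c)^2v^\eps+C_0\|z\|^2h^\eps\ge0 .
\]
Hence $\gamma(1)\ge\gamma(0)$. Letting $\eps\to0$, we get
\[
v_{\bar c}(zx)\ge v_c(x),\qquad\text{where }\bar c=c-\scal{\tilde N(x)}z+\tfrac12C_0\|z\|^2 .
\]
If $x\in\Omega$, it follows that $\tau(zx)<\bar c$.

Now let $x\to x_0$ in $\Omega$, and take $z=x_0yx^{-1}$, which tends to $\Ad_{x_0}y$. This gives \eqref{star} for $\|y\|\le C^{-1}$. Since $\tau$ and $N(x_0)$ are bounded, it holds for all $y$ with a larger constant.
\end{proof}

Taking $y=0$ in \eqref{star}, we see that $\tau=c$ on $\partial\Lambda_c$. Moreover $x_0y\in\Omega$ whenever $\Psi(y)>0$. Since $|y_k|\le C|y|^2$ for $k>m$ and $|y|\le1$, we also have
\begin{equation}\label{star2}
\tau(x_0y)\le c+\ell\,|y|+C|y|^2\quad\text{for }|y|\le1,\qquad\text{where }\ell=\|N(x_0)'\|\le C .
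\end{equation}

\begin{theorem}[optimal regularity]\label{optimal}
The functions $\mu=\cL^su$ and $\nabla_\G u$ are bounded. They are H\"older continuous with respect to $d$, of exponents $1-s$ and $s$ respectively.
\end{theorem}

\begin{proof}
Let $\sigma=1-s$. By \eqref{calculus} and \eqref{semiconvex},
\begin{equation}\label{dual}
\cL^\sigma\mu=\cL u\le C\quad\text{on bounded sets}.
\end{equation}
Fix $x_0\in\partial\Lambda$, and let $\ell$ be as in \eqref{star2}. In the first two steps we prove that
\begin{equation}\label{decay}
\mu(x_0y)\le C|y|^\sigma\qquad\text{for a.e. }y,
\end{equation}
with $C$ independent of $x_0$.

\textbf{Step 1: scales larger than $\ell$.} Let $\ell<r\le1$. By \eqref{star2} there is $\bar c=c+Cr^2$ such that $B_r(x_0)$ does not meet $\Lambda_{\bar c}$. So $\mu_{\bar c}=0$ in $B_r(x_0)$. By \eqref{mono}, $\mu_c-\mu_{\bar c}\ge0$, and therefore
\[
C^{-1}r^{2s-Q}\int_{B_r(x_0)}\mu\le G(\mu_c-\mu_{\bar c})(x_0)=(u_c-u_{\bar c})(x_0)\le\bar c-c=Cr^2 .
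\]
Thus the mean of $\mu$ on $B_r(x_0)$ is at most $Cr^{2\sigma}\le Cr^\sigma$. As $\mu$ is bounded, the bound $Cr^\sigma$ holds for all $r>\ell$. Summing over dyadic balls gives $[\mu(x_0\,\cdot)]_r\le Cr^\sigma$ for these $r$. By \eqref{dual} and Proposition \ref{interior} a),
\begin{equation}\label{large}
\mu(x_0y)\le C(\ell+|y|)^\sigma\qquad\text{for a.e. }y .
\end{equation}
If $\ell=0$, this is \eqref{decay}.

\textbf{Step 2: scales smaller than $\ell$.} Let $\ell>0$, and put
\[
\bar\mu(y)=\ell^{-\sigma}\mu(x_0\delta_\ell y),\qquad \Phi(y)=-\ell^{-2}\Psi(\delta_\ell y).
\]
The quadratic polynomial $\Phi$ has coefficients bounded independently of $x_0$, because $d_k\ge2$ for $k>m$. It satisfies $\Phi(0)=0$ and $\|\nabla_\G\Phi(0)\|=1$. By \eqref{large}, \eqref{dual} and \eqref{star},
\[
\bar\mu\le C(1+|y|)^\sigma,\qquad \cL^\sigma\bar\mu\le C\ \text{ in }B_2,\qquad \bar\mu=0\ \text{ in }\{\Phi<0\}.
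\]
Given $\eta\in(0,1)$, let $w$ be a sufficiently fine left mollification of $\bar\mu$, multiplied by $\chi_{B_1}$. Then $w\le C$ and $\{w>0\}\subset\{\Phi+\eta>0\}$. By \eqref{cut}, $\cL^\sigma w\le C$ in $B_{1/2}$.

We apply Lemma \ref{comp} in $B_{\rho/2}$, with $q=0$, taking as $\xi$ the barrier given by Lemma \ref{barrier} for $\Phi+\eta$. Passing to the limit, we obtain
\[
\bar\mu\le C(\Phi_+)^\sigma\le C|y|^\sigma\qquad\text{a.e.\ in }B_{\rho/4}.
\]
Together with \eqref{large}, this proves \eqref{decay}.

\textbf{Step 3: regularity of $\mu$.} By \eqref{decay}, $\mu\le C\dist(\cdot,\partial\Lambda)^\sigma$ a.e., and $\mu=0$ in $\Omega$. Let $x$ be an interior point of $\Lambda$, and let $r=\dist(x,\partial\Lambda)$. In $B_r(x)$ we have $\cL u=\cL\varphi$. So, by \eqref{calculus} and \eqref{dual}, the function
\[
w=\mu-\cL^s\varphi+\cL^s\varphi(x)
\]
satisfies $\cL^\sigma w=0$ in $B_r(x)$. Moreover $|w(xy)|\le C(r+|y|)^\sigma$. Proposition \ref{interior} b) gives $\|\nabla_\G\mu(x)\|\le Cr^{\sigma-1}$. This bound and the decay at $\partial\Lambda$ show that $\mu$ is $\sigma$-H\"older continuous.

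\textbf{Step 4: regularity of $u$.} We have
\[
u=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t\cL}\mu\,dt .
\]
The derivatives of $H_t$ have mean zero. So Step 3 gives, for $i,j\le m$,
\[
|X_je^{-t\cL}\mu|\le Ct^{-s/2},\qquad |X_iX_je^{-t\cL}\mu|\le Ct^{-(1+s)/2}.
\]
Since $\mu\in L^1$, we also have $|X_je^{-t\cL}\mu|\le Ct^{-(Q+1)/2}$. Hence $X_ju$ is bounded. If $d(x,y)=r$, then
\[
|X_ju(x)-X_ju(y)|\le C\int_0^{r^2}t^{s/2-1}dt+Cr\int_{r^2}^\infty t^{(s-3)/2}dt\le Cr^s.\qedhere
\]
\end{proof}

\begin{theorem}[dichotomy]\label{dichotomy}
Let $x_0\in\partial\Lambda$. If $N(x_0)'\ne0$, then $x_0$ is regular. If $N(x_0)'=0$, then $x_0$ is degenerate.
\end{theorem}

\begin{proof}
\textbf{Step 1: the case $\ell=\|N(x_0)'\|>0$.} Here the constants may depend on $x_0$. Since $v\ge0=v(x_0)$, we have $\nabla_\G v(x_0)=0$. So Theorem \ref{optimal} gives $v\le Cr^{1+s}$ in $B_r(x_0)$.

For the lower bound, let $b$ be the barrier of Lemma \ref{barrier} for $\sigma=s$ and $\Phi=\Psi/\ell$. By \eqref{star}, $x_0y\in\Omega$ whenever $b(y)>0$. As in \eqref{hsuper}, Theorem \ref{key} b) gives $\cL^s(h\chi_{B_{4L}})\ge C^{-1}$ in $\Omega\cap B_{2L}$. By Lemma \ref{comp},
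\[
h(x_0y)\ge C^{-1}\Psi(y)_+^s\qquad\text{for small }y .
\]
Let $e$ be the horizontal unit vector $N(x_0)'/\ell$. For small $t>0$ we have $\Psi(te)\ge\ell t/2$. By Theorem \ref{key} a) and c),
\[
\frac d{dt}v\big(x_0(te)\big)=\big(h\scal Ne\big)\big(x_0(te)\big)\ge C^{-1}t^s .
\]
Hence $v(x_0(te))\ge C^{-1}t^{1+s}$, and $x_0$ is regular.

\textbf{Step 2: a decomposition of $v$ when $\ell=0$.} By \eqref{star2} there is $C_1$ such that, for $j\ge0$,
\[
v_{c_j}>0\ \text{ in }B_{2^{-j}}(x_0),\qquad\text{where }c_j=c+C_14^{-j}.
\]
Put
\[
w_j=\frac{v_{c_j}-v_{c_{j+1}}}{c_j-c_{j+1}}\quad(j\ge0),\qquad g_j=w_{j-1}-w_j\quad(j\ge1).
\]
By \eqref{mono}, $1\ge w_0\ge w_1\ge\dots\ge0$. Also $\cL^sw_j\le0$ in $\G$, with equality in $B_{2^{-j-1}}(x_0)$. Hence
\[
g_j\ge0,\qquad \sum_jg_j\le1,\qquad \cL^sg_j=0\ \text{ in }B_{2^{-j-1}}(x_0).
\]
The function $F=v_{c_0}-C_1w_0$ is smooth near $x_0$. Summation by parts gives
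\begin{equation}\label{series}
v^J:=v_{c_J}-(c_J-c)w_J=F+C_1\sum_{j=1}^J4^{-j}g_j .
\end{equation}
By \eqref{mono}, $v^J\to v$ uniformly as $J\to\infty$.

\textbf{Step 3: the expansion.} Let $\gamma_j=g_j(x_0)$, so that $\sum\gamma_j\le1$. Let $P_F$ and $P_j$ be the parts of homogeneous degree at most two of the Taylor series of $F(x_0\,\cdot)$ and $g_j(x_0\,\cdot)$ at $0$. By Proposition \ref{interior} b) and d),
\begin{align*}
|P_j(y)|&\le C\gamma_j(1+2^j|y|)^2&&\text{for all }y,\\
|g_j(x_0y)-P_j(y)|&\le C\gamma_j(2^j|y|)^3&&\text{for }|y|<2^{-j-2}.
\end{align*}
So the series $P=P_F+C_1\sum_j4^{-j}P_j$ converges, and $P$ is a polynomial of homogeneous degree at most two.

Let $r=2^{-J-2}$ and $|y|<r$. We use the second estimate for $j\le J$ and the first for $j>J$. This gives
\[
|v(x_0y)-P(y)|\le Cr^2\Big(r+\sum_{j\ge1}\gamma_j\min\{1,2^{j-J}\}+\sum_{j>J}g_j(x_0y)\Big).
\]
The first sum tends to $0$ as $J\to\infty$, and the second is at most $1$. The partial sums of the second are the functions $w_J-w_k$ with $k>J$. They are nonnegative, and $\cL^s(w_J-w_k)\ge0$ in $B_{2r}(x_0)$. By Proposition \ref{interior} d), the mean of the second sum over $B_r$ is at most $C\sum_{j>J}\gamma_j$, which tends to $0$. Therefore
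\[
\sup_{B_r}|v(x_0\,\cdot)-P|\le Cr^2,\qquad r^{-Q}\int_{B_r}|v(x_0\,\cdot)-P|=o(r^2).
\]

Since $v\ge0=v(x_0)$, the first estimate shows that $P$ has no terms of degree $0$ or $1$. So the functions $r^{-2}v(x_0\delta_ry)$ are locally uniformly bounded, and they converge to $P$ in $L^1_{\rm loc}$ as $r\to0$. By \eqref{semiconvex} they are uniformly semiconvex along the integral curves of $X_1,\dots,X_m$. Hence their horizontal gradients are locally uniformly bounded, and the convergence is locally uniform.

Finally, $P$ is the sum of a quadratic form $p(y')$ and a linear function of the coordinates of the second layer. As $P\ge0$, the linear function vanishes and $p\ge0$.
\end{proof}

\begin{remark}
If $c<\max\varphi$ and $\cL\varphi(x_0)\ge0$, then $p\ne0$. In particular $\Lambda$ has density zero at the degenerate point $x_0$. Indeed, by \eqref{series}, $v^J+\varphi$ differs by a constant from $G\nu_J$, where
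\[
\nu_J=\mu_{c_J}+\tfrac43(\mu_{c_{J+1}}-\mu_{c_J})\ge\mu_{c_J},
\]
and $\nu_J$ vanishes near $x_0$. By \eqref{calculus},
\[
\Delta p=-\lim_{J\to\infty}\cL v^J(x_0)\ge\cL\varphi(x_0)+\lim_{J\to\infty}\int\mu_{c_J}(x_0y)K_{1-s}(y)\,dy .
\]
The last limit is positive, because $\mu_{c_J}$ increases with $J$ and is nonzero for large $J$.
\end{remark}

\begin{corollary}
If $d_k\le2$, then $X_ku$ is continuous. In particular, in groups of step two, $u$ is of class $C^1$ in the Euclidean sense.
\end{corollary}

\begin{proof}
The derivative $X_kv$ is smooth in $\Omega$ and vanishes a.e.\ in $\Lambda$. So it suffices to show that $X_kv(x)\to0$ as $x\to x_0\in\partial\Lambda$ within $\Omega$.

If $x_0$ is regular, then $hN'=\nabla_\G v\to0$ forces $h\to0$, and the claim follows. If $x_0$ is degenerate, let $\lambda$ be a limit value of $X_kv(x)$. By \eqref{semiconvex}, $v(x_0(te_k))\ge\lambda t-Ct^2$ for all $t$. Since $d_k\le2$, Theorem \ref{dichotomy} gives $v(x_0(te_k))=o(|t|)$. Hence $\lambda=0$.
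\end{proof}

\begin{theorem}[regularity of the free boundary]\label{fb}
Let $\Sigma=\{x\in\partial\Lambda:N(x)=0\}$ and $\alpha=\alpha_0/\kappa$. Then $\Sigma$ is closed, and $\partial\Lambda\setminus\Sigma$ is a Euclidean $C^{1,\alpha}$ hypersurface. A point $x$ of this hypersurface is non-characteristic if and only if $N(x)'\ne0$.
\end{theorem}

\begin{proof}
By Theorem \ref{key}, the Euclidean gradient of $v$ equals $hW$, where the vector $W$ is defined by $\scal{W(x)}{X_k(x)}=N_k(x)$ for $k=1,\dots,n$. It is locally $\alpha$-H\"older continuous in the Euclidean sense.

Let $x_0\in\partial\Lambda\setminus\Sigma$, let $x\in\partial\Lambda$ be close to $x_0$, and let $r$ be small. Since $h\ge0$, in the Euclidean ball of centre $x$ and radius $2r$ the function $v$ is nondecreasing along every unit vector $e$ with
\[
\scal{W(x)}e>Cr^\alpha .
\]
These directions form an open set. Moreover $v(x)=0$, and $x$ is a limit of points of $\Omega$. So for such $e$ and $0<t\le r$, the point $x+te$ lies in $\Omega$ and the point $x-te$ is interior to $\Lambda$.

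It follows that, near $x_0$, the free boundary is a Lipschitz graph in the direction $W(x_0)$. It also follows that
\[
|\scal{W(x)}{\bar x-x}|\le C\|\bar x-x\|^{1+\alpha}
\]
for any two of its points $x,\bar x$. Hence the graph is $C^{1,\alpha}$, with normal $W/\|W\|$. The fields $X_1,\dots,X_m$ are all tangent at $x$ exactly when $N(x)'=0$.
\end{proof}

\begin{theorem}[generic size of the exceptional sets]\label{generic}
Let $S_c$ be the set of degenerate points of $\partial\Lambda_c$, and let $\Sigma_c$ be as in Theorem \ref{fb}. For almost every $c>0$,
\[
\cH_d^{Q-1}(\partial\Lambda_c)+\cH_d^{Q-2}(S_c)+\cH^{n-1}(\partial\Lambda_c)+\cH^{n-2}(\Sigma_c)<\infty .
\]
\end{theorem}

\begin{proof}
Let $c,\bar c\ge c_*$, $x\in\partial\Lambda_c$ and $\bar x\in\partial\Lambda_{\bar c}$. Then $\tau(x)=c$ and $\tau(\bar x)=\bar c$. We apply \eqref{star} and \eqref{star2} at both points, and we use Theorem \ref{dichotomy}. This gives
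\begin{equation}\label{clean}
|c-\bar c|\le
\begin{cases}
C\|x-\bar x\|\le C\,d(x,\bar x)&\text{in all cases},\\
C\,d(x,\bar x)^2&\text{if }x\in S_c,\ \bar x\in S_{\bar c},\\
C\|x-\bar x\|^2&\text{if }x\in\Sigma_c,\ \bar x\in\Sigma_{\bar c}.
\end{cases}
\end{equation}

Cover $\supp\varphi$ by at most $Cr^{-Q}$ balls of radius $r$. For each ball, the heights $c\ge c_*$ for which $S_c$ meets it lie in an interval of length $Cr^2$. Let $n_r(c)$ be the number of these intervals that contain $c$. Then $S_c$ is covered by $n_r(c)$ of the balls, and
\[
\int r^{Q-2}n_r(c)\,dc\le C .
\]
By Fatou's lemma along $r=2^{-k}$, we get $\cH_d^{Q-2}(S_c)<\infty$ for almost every $c\ge c_*$.

The other three bounds follow in the same way from \eqref{clean}. For $\cH^{n-1}$ and $\cH^{n-2}$ we use a cover by $Cr^{-n}$ Euclidean balls. Finally, $c_*>0$ is arbitrary.
\end{proof}

Theorems \ref{optimal}, \ref{dichotomy}, \ref{fb} and \ref{generic} together prove the Theorem of Section \ref{intro}.

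\begin{remark}\label{sharp}
Let $0<c<\max\varphi$. Then $\mu$ is continuous and nonzero, so $\Lambda$ has interior points. Hence the integral curves of $X_1$ that cross $\partial\Lambda$ form a set of positive measure. A ball of radius $r$ meets a set of such curves of measure at most $Cr^{Q-1}$. So $\cH_d^{Q-1}(\partial\Lambda)>0$. By Theorem \ref{generic}, regular points exist for almost every such $c$, and the exponents in Theorem \ref{optimal} cannot be improved.

Now let $\G$ be the first Heisenberg group. Let $\varphi$ be invariant under rotations about the vertical axis, with $\varphi(0)=\max\varphi>0$. For $0<c<\varphi(0)$, Lemma \ref{mp} gives $u\le\varphi(0)-c$ after left mollification as in its proof, so $0\in\Lambda$. Thus $\partial\Lambda$ meets the axis. A rotation-invariant $C^1$ surface is characteristic at its points on the axis, so these points are degenerate for every such $c$. On the other hand, by the last line of \eqref{clean}, the heights $c$ for which $\Sigma_c$ meets the axis form a null set. So for almost every $c\in(0,\varphi(0))$ the $C^{1,\alpha}$ hypersurface of Theorem \ref{fb} contains characteristic points.
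\end{remark}

\begin{remark}\label{general}
Let $\psi$ be smooth, with $\{\psi>0\}$ bounded and nonempty. Take $\zeta\in C_c^\infty(\G)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{\psi>0\}$, and put $\varphi=\zeta(\psi+1)$. Then $(\varphi-1)_+=\psi_+$. The solution $u_1=G\mu_1$ is positive everywhere. So it also solves the problem with obstacle $\psi$, with the same contact set, and $u_1-\psi=v_1$ near this set. Hence the Theorem applies to $\psi$, and statement iv) applies to the obstacles $\psi-t$ for almost every $t>0$.
\end{remark}

\end{document}
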